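\documentclass[abstract=on, 11pt, a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage[left=3cm, right=2.5cm, top=2.5cm, bottom=3.5cm]{geometry}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}

\title{A Kazhdan--Margulis theorem for $\tilde{A}_2$-buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every discrete group of automorphisms of an $\tilde{A}_2$-building, exotic or not, has a vertex stabilizer whose order is bounded in terms of the order $q$ of the building alone. Consequently the covolumes of lattices on these buildings have a positive lower bound depending only on $q$, and for given $q$ and $k$ there are only finitely many lattices with at most $k$ orbits of vertices. The proof rests on a wall-connectedness property of sectors.
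\end{abstract}

\section{Introduction}

Kazhdan and Margulis proved in \cite{KM68} that a connected semisimple Lie group without compact factors has an identity neighbourhood which meets some conjugate of any given discrete subgroup trivially. In particular, the covolumes of its lattices are bounded away from zero. The analogue over local fields of positive characteristic is due to Raghunathan \cite{Ra89}. In terms of the Bruhat--Tits building it says that every discrete subgroup has a small vertex stabilizer somewhere. For the full automorphism group of a tree the statement is false: there are infinite ascending towers of lattices, whose covolumes tend to zero \cite{BK90}. The same happens for right-angled buildings \cite{Th06}. Farb, Hruska and Thomas \cite{FHT11} ask which covolumes and which towers occur for other non-positively curved complexes. A related finiteness problem goes back to Goldschmidt \cite{Go80}, who showed that the trivalent tree carries only finitely many edge-transitive lattices up to conjugacy.

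Among the irreducible affine buildings of dimension at least $2$, only those of dimension $2$ can be \emph{exotic}, i.e.\ not of Bruhat--Tits type. Exotic buildings of type $\tilde{A}_2$ are abundant \cite{Ro86}, and many of them have lattices (see the survey of examples in \cite{Ra19}). Their uniform lattices satisfy the normal subgroup theorem \cite{BFL23, LW26}, but they are not linear \cite{BCL19}. The arguments of \cite{KM68} and \cite{Ra89} take place in a linear group and do not apply to them. The closest results known to us need transitivity assumptions. Kantor, Liebler and Tits \cite{KLT87} determined the discrete chamber-transitive groups on Bruhat--Tits buildings, and Timmesfeld \cite{Ti89} studied chamber-transitive groups with finite stabilizers and classical rank $2$ residues. Radu \cite{Ra19} proved that the automorphism group of an exotic $\tilde{A}_2$-building is discrete if it is transitive on the panels of each type, and also in certain vertex-transitive cases of prime order. His bound on the stabilizers depends on how far the building is from being Moufang, so it is not uniform in the building.

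In this paper we settle the problems on small covolumes and towers for type $\tilde{A}_2$. We assume neither transitivity nor cocompactness, and the residues may be arbitrary finite projective planes.

\medskip
\noindent \textbf{Main result:} For each $q \geq 2$ there is a constant $N(q)$ such that every discrete group of automorphisms of an $\tilde{A}_2$-building of order $q$ has a vertex stabilizer of order at most $N(q)$.

\medskip
Theorem \ref{Theorem: main} and Corollary \ref{Cor: main} give a sharper form, which also bounds the distance to such a vertex. Since the constant does not depend on the building, we obtain the following consequences (Corollaries \ref{Cor: covolume} and \ref{Cor: finiteness}).

\medskip
\noindent \textbf{Corollary:} Every lattice on an $\tilde{A}_2$-building of order $q$ has covolume at least $1/N(q)$ and is contained in a maximal lattice. For given $q$ and $k$ there are, up to isomorphism, only finitely many pairs consisting of an $\tilde{A}_2$-building of order $q$ and a lattice on it with at most $k$ orbits of vertices.

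\medskip
Our constants are explicit but very large. We do not know whether the main result holds for the types $\tilde{C}_2$ and $\tilde{G}_2$.

The leading idea is taken from the work of Bischof and M\"uhlherr on twin buildings \cite{BM23}. They transport a local isometry along walls and show that it suffices that the graph formed by these transports is connected. In affine rank $3$ they verify this by generating a root group from the root groups whose walls cross its wall. We have no root groups, but their argument has a purely geometric counterpart in a single building (Proposition \ref{Prop: wall-connected}). It shows that the first wall of a sector on which an automorphism acts non-trivially is determined by a short initial piece of the sector. This takes over the role of the adjoint representation. Transport along single wall segments and the resulting approximate elations occur already in \cite{VMVS98} and \cite{Ra19}. The valuations we compute with are those of Van Maldeghem \cite{VM89}, and the plan of decreasing the depth of a stabilizer step by step is that of \cite{KM68}.

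\subsection*{Content of the paper}

Section $2$ collects standard facts on $\tilde{A}_2$-buildings and derives the formulas for valuations which we need. In Section $3$ we define the depth and the exit levels of an automorphism and prove the wall-connectedness property. It implies that the pointwise stabilizers of consecutive balls have bounded index in each other. Section $4$ contains the two main steps. Together they say that an automorphism which commutes with an approximate elation keeps its depth, up to an error of $3$, when the base vertex is moved in the direction of that elation. In Section $5$ we construct a sector along which the deep elements of a discrete group lose depth and, at the same time, supply the required elations. Comparing the two effects proves the main result.

\section{Preliminaries}

\subsection*{Buildings of type $\tilde{A}_2$}

\begin{convention}
Throughout, $X$ is a building of type $\tilde{A}_2$ and of finite \emph{order} $q \geq 2$, i.e.\ each panel lies in $q+1$ chambers. We regard $X$ as a CAT(0) simplicial complex with edges of length $1$ and with its complete system of apartments. The letter $d$ denotes the distance in the $1$-skeleton, and $B(v,n)$ is the set of vertices $w$ with $d(v,w) \leq n$.
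\end{convention}

The building at infinity of $X$ is a projective plane $\Pi$. A \emph{flag} is a pair $C = (x,L)$ consisting of a point $x$ and a line $L \ni x$ of $\Pi$. Interchanging points and lines is called \emph{duality}. The link of a vertex $v$ is a projective plane $\Pi_v$ of order $q$. For a point or line $\xi$ of $\Pi$ the ray $[v, \xi)$ lies in the $1$-skeleton, and its vertex adjacent to $v$ is the \emph{image} of $\xi$ in $\Pi_v$. This defines an epimorphism $\Pi \to \Pi_v$ which maps the points on a line onto the points on its image, and dually.

If $\xi$ is in the boundary of an apartment, then $\omega_\xi$ denotes the unit vector of that apartment pointing to $\xi$. For a flag $C = (x,L)$, the sector with tip $v$ and direction $C$ has the vertices
\[ v^C(a,b) := v + a\,\omega_x + b\,\omega_L \qquad (a, b \geq 0), \]
and $d(v, v^C(a,b)) = a+b$. The vertices with $a + b = k$ span the \emph{$k$-th wall} of the sector. We use the following standard facts (cf.\ \cite[Chapter $11$]{AB08} and \cite{We09}).

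\begin{enumerate}[label=(B\arabic*), leftmargin=*]
\item Each triangle of $\Pi$ is the boundary of a unique apartment. This apartment contains $v$ if and only if the image of the triangle in $\Pi_v$ is a triangle.

\item For each edge and each flag $C$ there is an apartment containing the edge and having $C$ in its boundary. Two apartments with a common flag in their boundaries intersect.

\item The convex hull of $v$ and $v^C(a,b)$ is the parallelogram with the vertices $v^C(i,j)$, where $i \leq a$ and $j \leq b$. In particular, these vertices are determined by $v$ and $v^C(a,b)$, and they are fixed by each type-preserving automorphism fixing $v$ and $v^C(a,b)$.

\item If $w = v^C(a,a)$ and the flag $C'$ has the same image as $C$ in $\Pi_w$, then $w = v^{C'}(a,a)$.
\end{enumerate}

\subsection*{Valuations}

Let $\xi, \eta$ be two points or two lines. We let $u_v(\xi, \eta)$ be the length of $[v, \xi) \cap [v, \eta)$. Thus $u_v(\xi, \xi) = \infty$, and $u_v(\xi, \eta) = 0$ means that $\xi$ and $\eta$ have different images in $\Pi_v$. The \emph{ultrametric inequality} $u_v(\xi, \zeta) \geq \min \{ u_v(\xi, \eta), u_v(\eta, \zeta) \}$ holds.

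\begin{lemma}\label{Lemma: branching}
For each flag $C = (x,L)$ and each $j \geq 0$ there is a line $M \ni x$ with $u_v(L,M) = j$, and dually.
\end{lemma}
\begin{proof}
Put $w := v^C(0,j)$. In $\Pi_w$ there are at least three lines through the image of $x$. Choose one which is not the image of $L$ and, if $j \geq 1$, does not contain the point $v^C(0,j-1)$. Lift it to a line $M \ni x$. Then $[v,w] \cup [w,M)$ is a geodesic ray which leaves $[v,L)$ at $w$.
\end{proof}

Let $\beta_\xi$ be $2/3$ times a Busemann function of $\xi$; it is unique up to an additive constant. On an apartment having $\xi$ in its boundary, $\beta_\xi$ is affine with gradient $-\frac{2}{3} \omega_\xi$. For a flag $C = (x,L)$ we put $\beta_C := \beta_x + \beta_L$. In an apartment having $C$ in its boundary, $\beta_C$ decreases by $1$ along $\omega_x$ and along $\omega_L$, and it is constant along $\omega_x - \omega_L$. By (B2) it changes by at most $1$ along every edge of $X$.

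For a point $x$ and a line $L$ we put $u_v(x,L) := \infty$ if $x \in L$, and otherwise
\begin{equation}\label{eq: definition}
u_v(x,L) := \beta_x(v) + \beta_L(v) - \inf_{w} \left( \beta_x(w) + \beta_L(w) \right),
\end{equation}
where $w$ runs over all vertices. The next lemma is a form of the axioms in \cite{VM89}; its proof also shows that the infimum is attained.

\begin{lemma}\label{Lemma: sine law}
If $x, y \in M$ and $y \in L$, then $u_v(x,L) = u_v(x,y) + u_v(M,L)$.
\end{lemma}
\begin{proof}
If $x \in L$, then $x = y$ or $M = L$, and both sides are infinite. Let $x \notin L$ and put $F := \beta_x + \beta_y - \beta_M$. In an apartment having $x$ and $y$ in its boundary we have $\omega_x + \omega_y = \omega_M$, so $F$ is constant on it. Any two such apartments intersect by (B2), and by (B1) they cover the vertices $w$ with $u_w(x,y) = 0$. Hence $F$ takes one value on all these vertices. Along each common edge of $[v,x)$ and $[v,y)$ it decreases by $\frac{2}{3} + \frac{2}{3} - \frac{1}{3} = 1$. Thus $u_v(x,y) - F(v)$ does not depend on $v$. Dually, the same is true for $u_v(M,L) - (\beta_M + \beta_L - \beta_y)(v)$.

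It follows that the function $v \mapsto u_v(x,y) + u_v(M,L)$ differs from $\beta_x + \beta_L$ by a constant. It is non-negative, and it vanishes on the apartment of a triangle $\{x, y, y'\}$ with $y' \in L$. Therefore it coincides with $u_v(x,L)$.
\end{proof}

\section{Wall-connected sets of flags}

\begin{convention}
In this section and the next one, all automorphisms are type-preserving.
\end{convention}

\subsection*{Depth and exit level}

\begin{definition}
Let $g$ be an automorphism fixing the vertex $v$. Its \emph{depth} $\dep_v(g)$ is the supremum of all $n$ such that $g$ fixes $B(v,n)$ pointwise. Its \emph{exit level} in the direction of a flag $C = (x,L)$ is
\[ e_v(g,C) := u_v(gx, L) = u_v(x, g^{-1}L). \]
We also write $e_v(g; x, L)$ for this number.
\end{definition}

\begin{lemma}\label{Lemma: exit level}
Let $g$ fix $v$ and let $C = (x,L)$ be a flag. The following statements and their duals hold.
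\begin{enumerate}[label=(\alph*), leftmargin=*]
\item If the line $M$ contains $x$ and $gx$, then $e_v(g,C) = u_v(gx,x) + u_v(M,L)$.

\item If $x \in L'$, then $u_v(gx,x) \leq \min \{ e_v(g;x,L), e_v(g;x,L') \} \leq u_v(gx,x) + u_v(L,L')$.

\item $\dep_v(g) = \min_{y} u_v(gy,y) = \min_{C'} e_v(g,C')$, where $y$ runs over all points and $C'$ over all flags.

\item If $g$ also fixes $w$, then $e_w(g,C) = e_v(g,C) + \beta_C(w) - \beta_C(v)$. In particular, $e_w(g,C) \leq e_v(g,C) + d(v,w)$, and if $w = v^C(a,b)$, then $e_w(g,C) = e_v(g,C) - a - b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assertion $(a)$ is Lemma \ref{Lemma: sine law}. Its dual reads $e_v(g,C) = u_v(gL,L) + u_v(x,y)$ for $y \in L \cap g^{-1}L$, and it follows from the same lemma. Assertion $(b)$ follows from $(a)$ and the ultrametric inequality. Taking $u_v(L,L') = 0$ in $(b)$ and arguing dually, we see that the minima of $u_v(gy,y)$, of $u_v(gM,M)$ and of $e_v(g,C')$ agree. Their common value is at least $n$ if and only if $g$ fixes $v^{C'}(n,0)$ and $v^{C'}(0,n)$ for all $C'$. Since the fixed set of $g$ is convex, this means that $g$ fixes $B(v,n)$ pointwise, and $(c)$ follows. If $g$ fixes $v$ and $w$, then $\beta_{gx}(w) - \beta_{gx}(v) = \beta_x(w) - \beta_x(v)$. Hence $(d)$ is a consequence of \eqref{eq: definition}.
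\end{proof}

The next lemma explains the terminology: an exit level which is less than twice the depth is the number of the first wall of the sector which the fixed set of $g$ does not cross.

\begin{lemma}\label{Lemma: first wall}
Let $\dep_v(g) \geq n$ and $0 \leq a, b \leq n$. Then $g$ fixes $v^C(a,b)$ if and only if $e_v(g,C) \geq a+b$.
\end{lemma}
\begin{proof}
We use induction on $a+b$, the case $a + b = 0$ being clear. By duality we may assume $a \geq 1$. Put $w := v^C(a-1,b)$. Each of the two conditions implies that $g$ fixes $w$, the first one by (B3) and the second one by induction. So we may assume $gw = w$. Let $C = (x,L)$ and let $L'$ be the second line through $x$ in the boundary of an apartment containing the sector. Then $u_w(L,L') = 0$, and Lemma \ref{Lemma: exit level}$(d)$ gives
\[ e_w(g;x,L') = e_v(g;x,L') - (a-1) \geq 1, \qquad e_w(g,C) = e_v(g,C) - (a+b-1). \]
By Lemma \ref{Lemma: exit level}$(b)$ we have $u_w(gx,x) \geq 1$ if and only if $e_v(g,C) \geq a+b$. The former condition says that $g$ fixes $v^C(a,b)$.
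\end{proof}

\subsection*{Wall-adjacent flags}

\begin{definition}
Let $j \geq 1$. Two flags $(x,L)$ and $(x',L')$ are \emph{$j$-close at $v$} if $u_v(x,x') \geq j$ and $u_v(L,L') \geq j$. They are \emph{$j$-wall-adjacent at $v$} if, in addition, $x = x'$ or $L = L'$.
\end{definition}

The sectors at $v$ of two $j$-wall-adjacent flags share a strip of width $j$ along one of their boundary rays. Hence their $k$-th walls have a panel in common for each $k \geq 1$. The path in the following proposition is the geometric form of a commutator of elements of the two simple root groups.

\begin{proposition}\label{Prop: wall-connected}
Any two flags which are $2j$-close at $v$ are joined by a sequence of four $j$-wall-adjacencies at $v$.
\end{proposition}
\begin{proof}
Let $(x,L)$ and $(x',L')$ be $2j$-close. By Lemma \ref{Lemma: branching} there is a line $M \ni x$ with $u_v(M,L) = j$. Then also $u_v(M,L') = j$. Let $y := M \cap L'$. Applying Lemma \ref{Lemma: sine law} twice, we obtain
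\[ u_v(x,y) + j = u_v(x,L') \geq u_v(x,x') \geq 2j. \]
Thus $u_v(x,y) \geq j$, and hence $u_v(y,x') \geq j$. The required sequence is $(x,L)$, $(x,M)$, $(y,M)$, $(y,L')$, $(x',L')$.
\end{proof}

\begin{corollary}\label{Cor: locality}
Let $\dep_v(g) \geq n$ and let $C, C'$ be $2j$-close at $v$. Then
\[ \min \{ e_v(g,C), n+j \} = \min \{ e_v(g,C'), n+j \}. \]
\end{corollary}
\begin{proof}
By the proposition and by duality it suffices to treat the case $C = (x,L)$, $C' = (x,L')$ with $u_v(L,L') \geq j$. Let $M$ be a line containing $x$ and $gx$. Then $\min \{ u_v(M,L), j \} = \min \{ u_v(M,L'), j \}$. As $u_v(gx,x) \geq n$, the assertion follows from Lemma \ref{Lemma: exit level}$(a)$.
\end{proof}

\begin{corollary}\label{Cor: index}
Put $\kappa := q^{2q^{10}}$. Let $n \geq 1$ and let $K$ be a group of automorphisms fixing $B(v,n)$ pointwise. Then the pointwise stabilizer of $B(v,n+1)$ in $K$ has index at most $\kappa$.
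\end{corollary}
\begin{proof}
Being $2$-close at $v$ is an equivalence relation, and the class of $C$ is determined by $v^C(2,0)$ and $v^C(0,2)$. So there are at most $(q^2+q+1)^2 q^4 \leq q^{10}$ classes. We choose a representative $C$ of each class. The $K$-orbit of $v^C(n+1,0)$ has at most $q^2$ elements. Hence the subgroup fixing all these vertices has index at most $\kappa$. Each of its elements has exit level at least $n+1$ in the direction of the representatives, and so in every direction by Corollary \ref{Cor: locality}. Now Lemma \ref{Lemma: exit level}$(c)$ applies.
\end{proof}

\begin{lemma}\label{Lemma: detection}
Let $g \neq 1$ fix $v$.
\begin{enumerate}[label=(\alph*), leftmargin=*]
\item Each point of $\Pi_v$ is the image of a point $x$ with $u_v(gx,x) \leq \dep_v(g) + 2$.

\item Each flag of $\Pi_v$ is the image of a flag $C$ with $e_v(g,C) \leq \dep_v(g) + 3$.
\end{enumerate}
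\end{lemma}
\begin{proof}
Let $P$ be a point of $\Pi_v$ and suppose that $u_v(gx,x) \geq k$ for all $x$ with image $P$. Let $L$ be a line whose image contains $P$. By Lemma \ref{Lemma: branching} it has two points $x, x'$ with image $P$ and $u_v(x,x') = 1$. Lemma \ref{Lemma: exit level}$(b)$ and its dual yield $u_v(gL,L) \geq k-1$. An arbitrary point $y$ lies on two such lines $L, L'$ with $u_v(L,L') = 1$, and in the same way we get $u_v(gy,y) \geq k-2$. Thus $\dep_v(g) \geq k-2$, which proves $(a)$.

For $(b)$ we lift the point of the given flag to a point $x$ as in $(a)$, and its line to two lines $L, L' \ni x$ with $u_v(L,L') = 1$. By Lemma \ref{Lemma: exit level}$(b)$, one of the flags $(x,L)$, $(x,L')$ has the required property.
\end{proof}

\section{Commuting automorphisms}

In this section $A$ is an apartment, $v$ is a vertex of $A$, and $C^+$ and $C^- = (p, \ell)$ are opposite flags in the boundary of $A$.

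\subsection*{The centralizer of an approximate elation}

Seen from $v$, the automorphism $h$ in the following proposition resembles a non-trivial elation with centre $p$ and axis $\ell$. Note that $D$ does not depend on $m$.

\begin{proposition}\label{Prop: centralizer}
Let $I, J \geq 1$ be integers, $D := 2I + 6J$ and $w := v^{C^-}(D,D)$. Let $h$ be an automorphism with $\dep_w(h) \geq 2D$ and $e_v(h,C^+) \leq I$. If $z$ commutes with $h$ and $\dep_v(z) \geq m$, then $u_v(zp,p) \geq m+J$ and $u_v(z\ell, \ell) \geq m+J$.
\end{proposition}
\begin{proof}
By duality it suffices to prove the second inequality. We show that $e_v(z;x,\ell) \geq m+J$ for each $x \in \ell$ with $u_v(x,p) = 0$. Since $q \geq 2$, there are two such points with different images in $\Pi_v$, so the dual of Lemma \ref{Lemma: exit level}$(b)$ then gives the assertion.

Assume that $e_v(z;x,\ell) < m+J$. Then $zx \neq x$, and we let $L$ be the line joining $x$ and $zx$. By Lemma \ref{Lemma: exit level}$(a)$ we have
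\[ u_v(zx,x) < m+J \qquad \text{and} \qquad t := u_v(L,\ell) < J. \]
By (B1) there is an apartment $A_1$ containing $v$ and having $p$ and $x$, and hence $C^-$, in its boundary.

\emph{Step 1: We have $u_v(hL,L) < I + 2J$.} Put $v' := v^{C^-}(0,t)$. Then $u_{v'}(L,\ell) = 0$, and $u_{v'}(x,p) = 0$ because $v' \in A_1$. Choose $y \in L$ with $u_{v'}(y,x) = 0$ and put $C := (y,L)$. By (B1) the apartment of the triangle $\{p,x,y\}$ contains $v'$. Hence it contains all vertices $v^{C^-}(a,b)$ with $b \geq t$, and in its boundary $C$ is opposite to $C^-$. Consequently, for $0 \leq s \leq D-t$, we have
\[ w^C(s,0) = v^{C^-}(D,D-s) = w^{C^+}(s,0), \qquad w^C(0,s) = v^{C^-}(D-s,D) = w^{C^+}(0,s), \]
and $v' = w^C(D-t,D)$. As $D - t \geq 2(I+1)$, the flags $C$ and $C^+$ are $2(I+1)$-close at $w$. By Lemma \ref{Lemma: exit level}$(d)$ we have $e_w(h,C^+) \leq 2D + I$, so Corollary \ref{Cor: locality} implies $e_w(h,C) \leq 2D+I$. Since $h$ fixes $v'$ and $v$, Lemma \ref{Lemma: exit level}$(d)$ now gives $e_{v'}(h,C) \leq I + t$ and $e_v(h,C) \leq I + 2t$. Finally, $u_v(hL,L) \leq e_v(h,C)$ by the dual of Lemma \ref{Lemma: exit level}$(a)$.

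\emph{Step 2: We have $u_v(hx,x) \geq D$.} In $A_1$ we have $\omega_x = \omega_\ell - \omega_p$ and therefore $w = (v + D\omega_x) + 2D\omega_p$. Thus $h$ fixes the vertex $v + D\omega_x$ of $[v,x)$.

\emph{Step 3.} Choose $y' \in hL$ with $u_v(x,y') = 0$ and let $L'$ be the line joining $x$ and $y'$. Lemma \ref{Lemma: sine law} and Step 2 yield
\[ u_v(L',hL) = u_v(x,hL) \geq u_v(x,hx) \geq D. \]
So the flags $(x,L')$ and $(hx,hL)$ are $D$-close at $v$. As $z$ commutes with $h$, we have $zhx = hzx \in hL$, i.e.\ $e_v(z;hx,hL) = \infty$. Now Corollary \ref{Cor: locality} and Lemma \ref{Lemma: exit level}$(a)$ imply
\[ m + I + 3J = m + D/2 \leq e_v(z;x,L') = u_v(zx,x) + u_v(L,L') < m + J + u_v(L,L'). \]
Hence $u_v(L,L') > I + 2J$. Since also $u_v(L',hL) \geq D > I+2J$, we obtain $u_v(L,hL) > I + 2J$. This contradicts Step 1.
\end{proof}

\subsection*{Transport of the depth along walls}

The point of the next proposition is that the loss of depth does not grow with $J$.

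\begin{proposition}\label{Prop: transport}
Let $m \geq J \geq 1$ and let $z$ be an automorphism with $\dep_v(z) \geq m$, $u_v(zp,p) \geq m+J$ and $u_v(z\ell,\ell) \geq m+J$. Then $\dep_w(z) \geq m-3$ for each $w$ in
\[ \Delta := \{ v^{C^-}(a,b) \mid a + b \leq J \}. \]
\end{proposition}
\begin{proof}
Note that $z$ fixes $\Delta$ pointwise. Let $p_1, p_2, p_3$ be the points in the boundary of $A$ and let $\ell_i$ be the side of this triangle opposite to $p_i$. Let $w \in \Delta$. We say that a point or line $\xi$ is \emph{stable at $w$} if $u_w(z\xi, \xi) \geq m-1$. By Lemma \ref{Lemma: exit level}$(b)$ and its dual, the line joining two stable points with different images in $\Pi_w$ is stable, and dually.

Let $C$ be a flag in the boundary of $A$. If $C$ contains $p$ or $\ell$, then $e_v(z,C) \geq m+J$ and $\beta_C(w) - \beta_C(v) \geq -J$. For the other three flags we have $e_v(z,C) \geq m$ and $\beta_C(w) \geq \beta_C(v)$. Thus $e_w(z,C) \geq m$ in all cases. By Lemma \ref{Lemma: exit level}$(b)$, all $p_i$ and all $\ell_i$ are stable at $w$.

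We call a point \emph{generic at $w$} if its image in $\Pi_w$ is not on the image of any $\ell_i$. We call a point of $\ell_i$ a \emph{unit point at $w$} if its image is different from the images of $p_1, p_2, p_3$. Let $T_i(w)$ be the statement that all unit points of $\ell_i$ at $w$ are stable at $w$.

\emph{Step 1: Any two of $T_1(w), T_2(w), T_3(w)$ imply the third one, and they imply that all generic points are stable at $w$.} By symmetry we may assume $T_1(w)$ and $T_2(w)$. Let $y$ be generic. Then $x_i := p_i y \cap \ell_i$ is a unit point for each $i$. The lines $p_1x_1$ and $p_2x_2$ are stable and have different images, so $y$ is stable. Hence the line $p_3y$ and the point $x_3$ are stable. Each unit point of $\ell_3$ arises from a generic point in this way.

\emph{Step 2: If $w, w' \in \Delta$ lie on a wall of $A$ with ends $p_i$ and $\ell_i$, then $T_i(w)$ and $T_i(w')$ are equivalent.} Let $x \in \ell_i$ be a unit point at $w$. For $j \neq i$, the apartment of the triangle $\{p_i, p_j, x\}$ contains $w$ by (B1), and hence it contains the whole wall. It follows that $x$ is a unit point at $w'$. Put $C := (x, xp_i)$. In this apartment $\omega_{p_i} = \omega_{xp_i} - \omega_x$, so $\beta_C$ is constant on the wall, and $e_w(z,C) = e_{w'}(z,C)$. Since $\ell_i$ is stable at $w$, we have $e_w(z;x,\ell_i) \geq m-1$. By Lemma \ref{Lemma: exit level}$(b)$, the point $x$ is therefore stable at $w$ if and only if $e_w(z,C) \geq m-1$. The same is true at $w'$, and Step 2 follows.

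\emph{Step 3.} We write $(a,b)$ for $v^{C^-}(a,b)$ and show by induction on $n = a+b$ that $T_1, T_2, T_3$ hold at all vertices of $\Delta$. For $n \leq 1$ the depth of $z$ at $(a,b)$ is at least $m-1$, so all points are stable. Let $n \geq 2$. If $a, b \geq 1$, then $(a,b)$ is joined to $(a-1,b)$ and to $(a,b-1)$ by walls of different directions, so Steps 2 and 1 apply. After that they apply to $(n,0)$, which is joined to $(n-1,0)$ and to $(n-1,1)$ by walls of different directions, and likewise to $(0,n)$.

Thus all generic points are stable at $w$. There is a point of $\Pi_w$ all of whose preimages are generic, so Lemma \ref{Lemma: detection}$(a)$ gives $\dep_w(z) \geq m-3$.
\end{proof}

\section{Discrete groups}

Let $\Gamma \leq \Aut(X)$ be \emph{discrete}, i.e.\ suppose that all vertex stabilizers $\Gamma_v$ are finite. We do not require $\Gamma$ to preserve types. For $n \geq 1$ we let $K_n(v)$ be the pointwise stabilizer of $B(v,n)$ in $\Gamma$. It is normal in $\Gamma_v$, and it is type-preserving because it fixes a chamber. We define
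\[ r(v) := \min \{ n \geq 0 \mid K_{n+1}(v) = 1 \}. \]
Then $\vert r(v) - r(w) \vert \leq d(v,w)$ for all vertices $v, w$. If $r(v) \geq 4$, then Corollary \ref{Cor: index} gives
\begin{equation}\label{eq: orders}
1 < \vert K_{r(v)}(v) \vert \leq \kappa \qquad \text{and} \qquad \vert K_{r(v)-3}(v) \vert \leq \kappa^4.
\end{equation}
The following constants depend only on $q$:
\[ T := 16\kappa^4, \quad J := 2T, \quad \mu := \kappa! + 1, \quad I := 6T\mu, \quad D := 2I + 6J, \quad n_0 := I + 2D. \]

\subsection*{Decreasing the depth}

In the next two statements we fix a vertex $v$ and an integer $k_1 \geq 1$, and we assume that $r(w) \geq n_0$ for all $w \in B(v, 2Tk_1)$. Given a flag $C$, we put
\[ v_i := v^C(i,i), \qquad o_k := v_{kT}, \qquad r_k := r(o_k). \]
Thus $d(o_k, o_{k+1}) = 2T$. For $k < k_1$ the group $K_{r_k-3}(o_k)$ fixes $B(o_k, 2T)$ pointwise, because $n_0 \geq 2T+3$.

\begin{lemma}\label{Lemma: sector}
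There is a flag $C$ such that
\begin{equation}\label{eq: sector}
e_{o_k}(g,C) < r_k + 2T \qquad \text{for all } 0 \leq k < k_1 \text{ and all } 1 \neq g \in K_{r_k-3}(o_k).
\end{equation}
\end{lemma}
\begin{proof}
We start with an arbitrary flag $C$ and modify it finitely many times. A \emph{modification at $v_i$} replaces $C$ by a flag with the same image in $\Pi_{v_i}$. By (B4) and (B3) it does not change $v_0, \ldots, v_i$.

We treat $k = 0, \ldots, k_1 - 1$ in turn. Let $g_0, g_1, \ldots$ be the non-trivial elements of $K_{r_k-3}(o_k)$; by \eqref{eq: orders} there are fewer than $\kappa^4$ of them. For $s = 0, 1, \ldots$ in turn we put $i := kT + 8s$ and use Lemma \ref{Lemma: detection}$(b)$ to modify $C$ at $v_i$ in such a way that
\[ e_{v_i}(g_s, C) \leq \dep_{v_i}(g_s) + 3. \]
All later modifications take place at vertices $v_{i'}$ with $i' \geq i+8$. So they preserve $v_{i+8}$, and by (B3) the final flag is $8$-close at $v_i$ to the flag just chosen. By Corollary \ref{Cor: locality}, applied with $j = 4$, the displayed inequality also holds for the final flag. We have $d(o_k, v_i) = 16s$ and hence $\dep_{v_i}(g_s) \leq r_k + 16s$. Now Lemma \ref{Lemma: exit level}$(d)$ gives
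\[ e_{o_k}(g_s,C) = e_{v_i}(g_s,C) + 16s \leq r_k + 32s + 3 < r_k + 2T. \qedhere \]
\end{proof}

\begin{proposition}\label{Prop: descent}
Let $C$ satisfy \eqref{eq: sector}. If $1 \leq k \leq k_1$ and $2Tk \geq r_0$, then $r_k < r_{k-1}$.
\end{proposition}
\begin{proof}
\emph{Step 1: Approximate elations at $o_k$.} For $0 \leq j \leq k$ we put $\rho_j := r_j - 2T(k-j)$. Then $\rho_0 \leq 0$, $\rho_k \geq n_0 > I$ and $\rho_{j+1} \leq \rho_j + 4T$. Hence for each $i \in \{1, \ldots, \mu\}$ there is an index $j < k$ with
\[ 6T(i-1) \leq \rho_j < 6T(i-1) + 4T. \]
Choose $1 \neq f_i \in K_{r_j}(o_j)$. As $0 \leq \rho_j < I$ and $r_j \geq I + 2D$, the distance $d(o_j,o_k) = r_j - \rho_j$ satisfies $2D < d(o_j,o_k) \leq r_j$. Therefore the vertex $w := v_{kT-D}$ lies between $o_j$ and $o_k$, and $B(w,2D) \subseteq B(o_j,r_j)$. Thus $f_i \in K_{2D}(w)$; in particular, $f_i$ fixes $o_k$. By \eqref{eq: sector} we have $r_j \leq e_{o_j}(f_i,C) < r_j + 2T$. So Lemma \ref{Lemma: exit level}$(d)$ gives $\rho_j \leq e_{o_k}(f_i,C) < \rho_j + 2T$, and hence
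\[ 6T(i-1) \leq e_{o_k}(f_i,C) < 6Ti. \]
Consequently, the exit levels of $f_1, \ldots, f_\mu$ at $o_k$ in the direction of $C$ are strictly increasing and less than $I$.

\emph{Step 2: An approximate elation centralizing $Z := K_{r_k}(o_k)$.} The $f_i$ normalize $Z$, and $\vert Z \vert \leq \kappa$ by \eqref{eq: orders}. As $\mu > \kappa!$, there are $i < i'$ such that $h := f_i^{-1} f_{i'} \in K_{2D}(w)$ centralizes $Z$. Put $t := e_{o_k}(f_i,C) < I$. Since $o_k = w^C(D,D)$, we have $e_w(f_i,C) = 2D + t < e_w(f_{i'},C)$. Choose $a, b \leq 2D$ with $a + b = 2D+t+1$. By Lemma \ref{Lemma: first wall} the vertex $w^C(a,b)$ is fixed by $f_{i'}$ but not by $f_i$. So it is not fixed by $h$, and the same lemma yields $e_w(h,C) \leq 2D+t$. Hence $e_{o_k}(h,C) \leq I$.

\emph{Step 3: Conclusion.} Let $A$ be an apartment containing the sector with tip $v$ and direction $C$. Put $C^+ := C$ and let $C^-$ be the opposite flag in the boundary of $A$. Then $w = o_k^{C^-}(D,D)$ and $o_{k-1} = o_k^{C^-}(T,T)$. Let $1 \neq z \in Z$. We apply Propositions \ref{Prop: centralizer} and \ref{Prop: transport} at the vertex $o_k$, with $m = r_k \geq J = 2T$, and obtain
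\[ \dep_{o_{k-1}}(z) \geq r_k - 3. \]
Assume that $r_k \geq r_{k-1}$. Then $z \in K_{r_{k-1}-3}(o_{k-1})$, and \eqref{eq: sector} implies
\[ r_k \leq \dep_{o_k}(z) \leq e_{o_k}(z,C) = e_{o_{k-1}}(z,C) - 2T < r_{k-1}. \]
This is a contradiction.
\end{proof}

\begin{theorem}\label{Theorem: main}
Let $X$ be an $\tilde{A}_2$-building of order $q$ and let $\Gamma \leq \Aut(X)$ be discrete. For each vertex $v$ there is a vertex $w$ with $d(v,w) \leq 6T \, r(v)$ such that $\Gamma_w$ acts faithfully on $B(w,n_0)$.
\end{theorem}
\begin{proof}
Otherwise $r(w) \geq n_0$ for all $w \in B(v, 2Tk_1)$, where $k_1 := 3r(v)$. Choose $C$ as in Lemma \ref{Lemma: sector} and put $k_0 := \lceil r_0/2T \rceil$. Then $1 \leq k_0 \leq r_0$ and $r_{k_0-1} \leq r_0 + 2T(k_0-1) \leq 2r_0$. By Proposition \ref{Prop: descent} we have $r_k < r_{k-1}$ for $k_0 \leq k \leq k_1$. These are at least $2r_0 + 1$ steps, so $r_{k_1} < 0$, which is impossible.
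\end{proof}

\begin{corollary}\label{Cor: main}
Put $N(q) := (2q^2+2q+2)! \, \kappa^{n_0}$. Then the vertex $w$ in the previous theorem satisfies $\vert \Gamma_w \vert \leq N(q)$.
\end{corollary}
\begin{proof}
The group $\Gamma_w / K_1(w)$ acts faithfully on the $2(q^2+q+1)$ neighbours of $w$. Since $K_{n_0}(w) = 1$, Corollary \ref{Cor: index} gives $\vert K_1(w) \vert \leq \kappa^{n_0}$.
\end{proof}

\subsection*{Lattices}

The \emph{covolume} of a discrete group $\Gamma \leq \Aut(X)$ is $\vol(\Gamma) := \sum_v 1/\vert \Gamma_v \vert$, where $v$ runs over representatives of the $\Gamma$-orbits of vertices. The group $\Gamma$ is a \emph{lattice} if its covolume is finite.

\begin{corollary}\label{Cor: covolume}
Let $\Gamma$ be a lattice on an $\tilde{A}_2$-building $X$ of order $q$. Then $\vol(\Gamma) \geq 1/N(q)$, and $[\Gamma' : \Gamma] \leq N(q) \vol(\Gamma)$ for each discrete group $\Gamma'$ with $\Gamma \leq \Gamma' \leq \Aut(X)$. In particular, $\Gamma$ is contained in a maximal lattice, and $\Aut(X)$ contains no infinite strictly ascending tower of lattices.
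\end{corollary}
\begin{proof}
The first assertion follows from Corollary \ref{Cor: main}. Decomposing each $\Gamma'$-orbit into $\Gamma$-orbits, we get $\vol(\Gamma) = [\Gamma' : \Gamma] \vol(\Gamma')$. The remaining assertions follow by applying the first one to $\Gamma'$.
\end{proof}

\begin{corollary}\label{Cor: finiteness}
Let $q \geq 2$ and $k \geq 1$. Up to equivariant isomorphism there are only finitely many pairs $(X, \Gamma)$, where $X$ is an $\tilde{A}_2$-building of order $q$ and $\Gamma \leq \Aut(X)$ is a discrete group with at most $k$ orbits of vertices.
\end{corollary}
\begin{proof}
Let $w$ be a vertex with $\vert \Gamma_w \vert \leq N(q)$. Each orbit of vertices meets $B(w,k-1)$, and for adjacent vertices $v, v'$ we have $\vert \Gamma_{v'} \vert \leq 2(q^2+q+1) \vert \Gamma_v \vert$. Hence the orders of the stabilizers of all simplices are bounded in terms of $q$ and $k$, and so is the number of orbits of simplices. There are therefore only finitely many possibilities for the complex of groups associated with the action of $\Gamma$ on the poset of simplices of $X$. As $X$ is simply connected, this complex of groups determines the pair $(X, \Gamma)$ (cf.\ \cite[Chapter III.$\mathcal{C}$]{BH99}).
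\end{proof}

\end{document}
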